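\documentclass[letter,aps,amsmath,amssymb,10pt,onecolumn]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\begin{document}

\title{SLOW COOLING OF A RANGE-FREE SPIN GLASS: A GUARANTEE FOR SIMULATED ANNEALING}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ordinary simulated annealing is proved to bring the Ising Sherrington-Kirkpatrick model to an energy per spin below $-0.73$, more than 95\% of the ground-state value, in a number of sweeps independent of the system size. Any sufficiently slow schedule will do. The proof does not require equilibration. It combines the second law of thermodynamics with a count of metastable states.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the energy reached by a frustrated many-body system which is cooled slowly, yet far too fast to stay in equilibrium.

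`Simulated annealing' \cite{KGV} here means single-spin-flip dynamics for the given cost function at a gradually falling temperature, with nothing else added. `Slowly' means that the number of sweeps is large but is held fixed as the number of spins $N$ tends to infinity.

Sherrington's overview of range-free systems \cite{DS} presents the Sherrington-Kirkpatrick (SK) model \cite{SK} as an optimization problem and annealing as the natural algorithm for it. There the minimum cost is obtained from the equilibrium theory as $T\to0$, although the dynamics is recognised not to equilibrate in the spin glass phase. What the algorithm itself achieves is thus left open. We give a rigorous bound on it, valid at all temperatures.

\section{Annealing the Sherrington-Kirkpatrick model}

The Hamiltonian is
\begin{equation}
H=-\tfrac12\sigma\cdot J\sigma;\qquad \sigma_i=\pm1,
\end{equation}
with $J$ symmetric, $J_{ii}=0$, and the $J_{ij}$, $i<j$, independent Gaussians of mean zero and variance $1/N$. The local fields are $h=J\sigma$. At unit rate each spin is redrawn with mean $\tau_i=\tanh\beta h_i$. The initial configuration is uniformly random and
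\begin{equation}
\beta=1/T=b(t/\Theta);\qquad 0\le t\le\Theta,
\end{equation}
where $b$ is any fixed, continuously differentiable, strictly increasing function with $b(0)=0$. About $N\Theta$ updates are made in all.

\subsection{Earlier work}

Parisi's theory \cite{Parisi,Talagrand} gives a transition at $T=1$ and a ground-state energy per spin of $-0.76317$ \cite{SO}. Annealing is now known to sample the Gibbs distribution in polynomial time for all $T>1$ \cite{HLY,DHMR}, and polynomial mixing has been announced at $T=1$ \cite{OAI}. These results reach the energy $-1/2$. At low temperature the mixing time is exponential in $N$ \cite{Sellke25}. Dynamical mean-field theory predicts that the energy nevertheless approaches its equilibrium value \cite{CuKu}, but this is unproved. An exact limiting energy is known for low-temperature Langevin dynamics of pure spherical models \cite{Sellke24}. We know of no corresponding guarantee for annealing into the Ising spin glass phase.

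Among other algorithms, rounding the leading eigenvector of $J$ gives $-2/\pi\approx-0.637$ \cite{ALR}. Simulations give $-0.726$ for a sudden quench to $T=0$ and $-0.723$ for greedy descent, while `reluctant' descent appears to reach the ground-state energy \cite{Erba}. Message-passing algorithms built from Parisi's solution provably approach that energy \cite{Montanari,AMS}, their hypothesis of full replica symmetry breaking having recently been established \cite{Lopatto,Chen}. They remain the better optimizers. Our concern is the physical dynamics, which has no such input.

\subsection{The result}

It is convenient to let $e$ denote {\it minus} the energy per spin. Define a reference energy $e_0$ and entropy $S_0$ by
\begin{equation}
(e_0,S_0)=\begin{cases}
(\beta/2,\ \ln2-\beta^2/4), & T\ge1,\\
(0.747-0.2475\,T^2,\ 0.495\,T-0.0514), & 1/2<T<1,\\
(e_j,\ S_j), & T_{j+1}<T\le T_j,
\end{cases}
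\label{ref}
\end{equation}
with the constants of Table I and $T_{10}=0$.

\begin{table}[h]
\caption{The reference curve for $T\le1/2$.}
\begin{tabular}{c|cccccccccc}
$j$&0&1&2&3&4&5&6&7&8&9\\ \hline
$T_j$&0.50&0.47&0.44&0.41&0.38&0.35&0.32&0.29&0.25&0.20\\
$e_j$&0.6854&0.6945&0.7024&0.7092&0.7150&0.7197&0.7235&0.7264&0.7289&0.7303\\
$S_j$&0.1955&0.1761&0.1580&0.1412&0.1259&0.1122&0.1003&0.0902&0.0800&0.0728
\end{tabular}
\end{table}

\noindent{\bf Theorem.} {\it For every $\epsilon>0$,}
\begin{equation}
\lim_{\Theta\to\infty}\limsup_{N\to\infty}\frac1\Theta\int_0^\Theta
{\rm Prob}\left\{H(\sigma(t))/N>-e_0(\beta(t))+\epsilon\right\}dt=0 .
\label{main}
\end{equation}

The probability is over both couplings and dynamics. In particular, if the cooling ends below $T=1/5$, then the best configuration visited has $H<-0.73N$ with probability arbitrarily close to one, for a suitable $\Theta$ independent of $N$.

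\section{General structure of the argument}

Given $J$, let $\nu_t$ be the distribution of $\sigma(t)$, $-e$ its mean energy per spin and $S$ its Shannon entropy per spin. The second law takes the form
\begin{equation}
\frac{d}{dt}(\beta e+S)=\dot\beta e+\frac{\cD(\nu_t)}N;\qquad
\cD(\mu)=\sum_i\mu\left[(a_i-\tau_i)(\tanh^{-1}a_i-\beta h_i)\right]\ge\sum_i\mu[(a_i-\tau_i)^2],
\label{second}
\end{equation}
where $a_i$ is the mean of $\sigma_i$ under $\mu$ given the other spins. The argument has three parts:
\newline (i) the total entropy production is $O(N)$, so $\cD/N$ is small at most times;
\newline (ii) when it is small, $\nu_t$ is a mixture of Thouless-Anderson-Palmer (TAP) states \cite{TAP}, and counting these bounds $S$ from above;
\newline (iii) eqn.~(\ref{second}) bounds $\beta e+S$ from below, and so $e$ must be large.

A TAP state is described by the distribution $\pi$, over sites, of an effective field $y$. We write $\langle\cdot\rangle$ for the average over $\pi$, and
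\begin{equation}
m=\tanh y,\quad w=1-m^2,\quad s=\ln2\cosh y-my;\qquad
q=\langle m^2\rangle,\quad v=1-q,\quad \chi=\beta v,\quad
d=\frac{\langle my\rangle-\beta^2qv}{2\beta q}.
\end{equation}
With ${\rm KL}(\pi)$ the relative entropy of $\pi$ with respect to the centred Gaussian of variance $\beta^2q$, put
\begin{equation}
e(\pi)=\frac{\langle my\rangle}{2\beta}+\frac\chi2=qd+\frac\beta2(1-q^2),\qquad
\Sigma(\pi)=d^2-{\rm KL}(\pi),\qquad
S(\pi)=\langle s\rangle-\frac{\chi^2}4+\Sigma(\pi).
\label{func}
\end{equation}
Here $\Sigma$ is the annealed complexity of Bray and Moore \cite{BM}; see also \cite{FMM}. We call $\pi$ `admissible' if it has a finite second moment, $q>0$, $\Sigma(\pi)\ge0$, and it obeys Plefka's condition $\beta^2\langle w^2\rangle\le1$ \cite{Plefka}.

Let $\kappa$ equal $-\beta/2$, $0$ and $1.31$ respectively in the three ranges of eqn.~(\ref{ref}). The expectation $\E$ always includes a Lipschitz cut-off, equal to one for $\|J\|\le5/2$ and zero for $\|J\|\ge3$. This is harmless, since $\|J\|\to2$ in probability.

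\medskip\noindent{\bf Proposition A.} {\it On each temperature interval of eqn.~(\ref{ref}), end-points with $0<T<\infty$ included, every admissible $\pi$ with $e(\pi)\le e_0$ has $S(\pi)\le S_0+\kappa(e_0-e(\pi))$.}

\medskip\noindent{\bf Proposition B.} {\it For each $\epsilon>0$ there is $\delta>0$ with the following property. For any $\Theta$, all sufficiently large $N$, and any $t$ with $\beta(t)\ge\epsilon$ and $\E\cD(\nu_t)\le\delta N$, with probability at least $1-\epsilon$ over $J$,}
\begin{equation}
\text{\it either}\quad e\ge e_0-\epsilon\qquad\text{\it or}\quad S\le S_0+\kappa(e_0-e)+\epsilon.
\label{alt}
\end{equation}

To deduce the theorem, consider $\phi_0=\beta e_0+S_0$. Within each interval $d\phi_0/d\beta=e_0$. At the junctions $\phi_0$ does not increase with $\beta$, as substitution shows; within the table this is the inequality $e_{j+1}-e_j\le T_{j+1}(S_j-S_{j+1})$. By eqn.~(\ref{second}) the deficit $Y=\phi_0-\beta e-S$ therefore obeys $dY\le(e_0-e)\,d\beta$.

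Since $|e|\le3/2$, we have $\int\cD\,dt\le CN$, and also $Y\le2\beta_1$ when $\beta$ reaches a small value $\beta_1>\epsilon$. From then on eqn.~(\ref{alt}) gives
\begin{equation}
e_0-e\le\epsilon+(Y_++\epsilon)/(\beta-\kappa),
\label{gron}
\end{equation}
except on a set of $(J,t/\Theta)$ of measure at most $\epsilon+C/(\delta\Theta)$. Apply Gronwall's inequality and let $N\to\infty$, $\Theta\to\infty$ and $\epsilon\to0$ in turn. Because $\beta-\kappa=3\beta/2$ for $\beta\le1$, the limit satisfies
\begin{equation}
\E Y_+\le2\beta_1\exp\int_{\beta_1}^{b(1)}\frac{d\beta}{\beta-\kappa}\le C\beta_1^{1/3}.
\end{equation}
As $\beta_1$ is arbitrary, $\E Y_+\to0$. Eqn.~(\ref{gron}) then gives eqn.~(\ref{main}) for the mean energy. The variance of $H/N$ under $\nu_t$ is $O(1/N)$ by eqn.~(\ref{grad}) below, and the theorem follows.

\section{Methodologies}

This section derives Proposition B from Proposition A. Several of its ideas are borrowed. Distributions of small entropy production were used to analyse slowly mixing chains in \cite{LSD}, and were related to the fluctuation-dissipation theorem in \cite{CDK}. Defining metastable states through a finite evolution time follows \cite{BK}. Separating the energy of a magnetization from that of the fluctuations about it follows \cite{TAP,Subag}.

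\subsection{Estimates over finite times}

Let $\partial_if$ be half the difference between the values of $f$ at $\sigma_i=\pm1$. The generator is $\cL f=\sum_i(\tau_i-\sigma_i)\partial_if$, and $P_u=e^{u\cL}$. Constants $C$ are independent of $N$ and of all times, while $C_u$ may depend on the time $u$. Directly,
\begin{align}
\partial_j\cL f-\cL\partial_jf&=-\partial_jf+\sum_i(\partial_j\tau_i)(\partial_if-2\sigma_j\partial_i\partial_jf),\label{comm}\\
\cL f^2-2f\cL f&=2\sum_i(1-\sigma_i\tau_i)(\partial_if)^2.\label{carre}
\end{align}
The matrix $\partial_j\tau_i=\beta(1-\tau_i^2)J_{ij}+O(J_{ij}^2)$ has bounded norm, because $\sum_iJ_{ij}^2\le9$. Also $|\partial_j\tau_i|\le C|J_{ij}|(1-\sigma_i\tau_i)^{1/2}$. By the Cauchy-Schwarz inequality the last term of eqn.~(\ref{comm}) is thus controlled by eqn.~(\ref{carre}) applied to $\partial_jf$, so that $\cL|\nabla f|^2-2\nabla f\cdot\nabla\cL f\ge-C|\nabla f|^2$. Differentiating $P_{u'}|\nabla P_{u-u'}f|^2$ and $P_{u'}(P_{u-u'}f)^2$ in $u'$, as in \cite{BE}, gives
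\begin{equation}
|\nabla P_uf|^2\le C_uP_u|\nabla f|^2,\qquad P_uf^2-(P_uf)^2\le C_uP_u|\nabla f|^2.
\label{grad}
\end{equation}
The same holds when $\beta$ depends on time. Since the starting distribution is a product, any $f$ with $|\nabla f|^2\le C/N$ has variance $O(1/N)$ at any fixed time.

If each $A_i$ is independent of $\sigma_i$, eqn.~(\ref{second}) implies
\begin{equation}
\Big|\mu\sum_i(\sigma_i-\tau_i)A_i\Big|^2\le\cD(\mu)\,\mu\sum_i|A_i|^2 .
\label{ls}
\end{equation}
Taking $A_i=\partial_iP_{u'}f$ and integrating over $u'$ yields approximate stationarity,
\begin{equation}
|\mu P_uf-\mu f|\le C_u\sqrt{\cD(\mu)/N}\qquad\text{if }|\nabla f|^2\le C/N.
\label{stat}
\end{equation}

Call a vector $F=(F_i(\sigma))$ `regular' if $|F|^2\le CN$ and the matrix $\partial_kF_i$ has bounded norm. By eqn.~(\ref{grad}), $P_uF$ is then regular too. Write $(F,G)=N^{-1}\sum_i{\rm Cov}_\mu(F_i,G_i)$, without complex conjugation. For regular $F$ and $G$, use eqn.~(\ref{ls}) with $A_k=[F-\mu F-(\sigma_k-\tau_k)\partial_kF]\cdot\partial_kG$. This yields approximate reversibility,
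\begin{equation}
(F,\cL G)=-\mathcal E(F,G)+O\big(\sqrt{\cD(\mu)/N}\big);\qquad
\mathcal E(F,G)=N^{-1}\sum_k\mu[(\sigma_k-\tau_k)^2\,\partial_kF\cdot\partial_kG].
\label{rev}
\end{equation}

\subsection{Metastable states}

Suppose that Proposition B fails. Then there is a sequence of counter-examples $\nu=\nu_t$ with $\E\cD(\nu)/N\to0$, along which $\beta$ converges within one interval of eqn.~(\ref{ref}). We may take $N$ to grow so fast that any negative power of $N$ overwhelms constants depending on the times involved. Limits below are along this sequence.

Draw $\sigma^0$ from $\nu$ and $r$ uniformly from $[0,R]$. Holding $\beta$ fixed, define the `metastable state' $\mu=P_r(\sigma^0,\cdot)$. Integrating eqn.~(\ref{second}) gives $\E\cD(\mu P_u)\le CN/R$ for every $u\ge0$. We claim that if $R\to\infty$ slowly enough, then
\begin{equation}
\lim_{L\to\infty}\limsup\E\,\delta_L^2=0;\qquad \delta_L^2=(P_L\sigma,P_L\sigma).
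\label{plateau}
\end{equation}
Indeed the functions $N^{-1}\E\nu|P_u\sigma|^2$ are uniformly Lipschitz in $u$, so along a subsequence they converge to some $q^*(u)$. By Jensen's inequality and eqn.~(\ref{stat}), $q^*$ is non-increasing. For fixed $R$, again by eqn.~(\ref{stat}), $\E\delta_L^2$ tends to the average of $q^*(L)-q^*(L+r)$, which is at most $q^*(L)-q^*(\infty)$. A diagonal choice of $R$ proves the claim.

We also choose $R$ so that the energies per spin of $\nu$ and $\nu P_r$ differ by $o(1)$. Eqn.~(\ref{second}) then shows that
\begin{equation}
S(\nu)\le S(\nu P_r)+o(1)\quad\text{in probability}.
\label{later}
\end{equation}
Below, $\simeq$ denotes equality up to a term whose mean modulus tends to zero at fixed $L$.

\subsection{A fluctuation-dissipation identity}

Let $F$ be regular and $G=A\sigma$, with $A$ a matrix of bounded norm. Both may depend on $J$, $\sigma^0$ and $r$. Put $K(f,f')=P_L(ff')-P_Lf\,P_Lf'$ and let a superscript $ij$ denote the derivative in $J_{ij}=J_{ji}$. We show that
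\begin{equation}
\E(F,JG)=\beta\,\E(\sigma,F)(\sigma,G)+N^{-2}\sum_{i\ne j}\E\mu\left[K(F_i^{ij},G_j)+K(F_i,G_j^{ij})\right]+O(\E\delta_L)+o(1),
\label{fdt}
\end{equation}
where the constant in $O(\E\delta_L)$ is independent of $L$.

First consider the correlation function $c_F(u)=(\sigma,P_uF)$ on $[0,2L]$. By eqn.~(\ref{rev}), $c_F(u)\simeq(P_{u'}\sigma,P_{u-u'}F)$ uniformly for $0\le u'\le u$. This has two consequences:
\newline (a) taking $u'=L$, we have $|c_F(u)|\le C\delta_L+o(1)$ for $u\ge L$;
\newline (b) taking $u'=u/2$, $c_F$ is uniformly close to a function of total variation at most $C+o(1)$.
\newline
For (b), note that the derivative of that function is $\simeq-\mathcal E(P_{u/2}\sigma,P_{u/2}F)$. Apply the Cauchy-Schwarz inequality and $\int_0^{2L}\mathcal E(P_{u/2}\bar F,P_{u/2}F)\,du\le(\bar F,F)+o(1)$, which also follows from eqn.~(\ref{rev}).

Next put $K_{ij}=K(F_i,G_j)$. By eqn.~(\ref{grad}) this matrix has norm at most $C_L$ at every configuration. By eqn.~(\ref{stat}),
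\begin{equation}
N^{-1}\sum_{ij}J_{ij}\,\mu K_{ij}\simeq(F,JG)-(P_LF,JAP_L\sigma)=(F,JG)+O(\delta_L).
\label{split}
\end{equation}
Gaussian integration by parts replaces $J_{ij}$ on the left by $N^{-1}\partial/\partial J_{ij}$. The derivative can act in three places.

(i) It can act on the cut-off or on the distribution of the history leading up to a sample of $\mu$. This inserts a factor $Z_{ij}$. For the history, $Z_{ij}$ is the sum of $\beta\sigma_j(\sigma_i^{\rm new}-\tau_i)$ over updates of $i$, plus the same with $i\leftrightarrow j$. It is a martingale of variance at most $C(\Theta+R)$. Since $\sum_{ij}|K_{ij}|^2\le C_LN$, the contribution is $O(N^{-1/2})$.

(ii) It can act on $F$ or $G$. This gives the sum in eqn.~(\ref{fdt}).

(iii) It can act on $P_L$. Here
\begin{equation}
P_L^{ij}=\int_0^LP_{L-u}\cL^{ij}P_u\,du;\qquad \cL^{ij}=\beta(1-\tau_i^2)\sigma_j\partial_i+\beta(1-\tau_j^2)\sigma_i\partial_j .
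\end{equation}
For a given starting point $\sigma$, this operator is applied to $\hat F_i\hat G_j$, where $\hat F=F-P_LF(\sigma)$ and similarly for $\hat G$. Now $P_u(\hat F_i\hat G_j)$ is $P_u\hat F_i\,P_u\hat G_j$ plus a covariance matrix. That matrix, $\partial_iP_uG_j$ and $\partial_jP_uF_i$ all have bounded norms, hence absolute row and column sums $O(\sqrt N)$, and they contribute $O(N^{-1/2})$. What remains is
\begin{equation}
\int_0^Ldu\;\E\Big[\mathcal R_F(\sigma')\,N^{-1}\sigma'\cdot\big(P_uG(\sigma')-P_LG(\sigma)\big)+(F\leftrightarrow G)\Big];\qquad
\mathcal R_F=\frac\beta N\sum_i(1-\tau_i^2)\,\partial_iP_uF_i,
\label{resp}
\end{equation}
where $\sigma$ is drawn from $\mu$ and evolves to $\sigma'$ in time $L-u$.

Given $\mu$, the overlap in eqn.~(\ref{resp}) has variance $O(1/N)$ by eqn.~(\ref{grad}), while $|\mathcal R_F|\le C_L$. The average therefore factorizes. The overlap has mean $\simeq c_G(u)-c_G(2L-u)$. For the response, observe that $(\sigma_i-\tau_i)f-(1-\tau_i^2)\partial_if$ is $\sigma_i-\tau_i$ times a quantity independent of $\sigma_i$. Eqn.~(\ref{ls}) for $\mu P_{L-u}$ thus allows us to replace $\mathcal R_F$ by $-\beta N^{-1}\cL\sigma\cdot P_uF$. As $\cL\sigma=\tau-\sigma$ is regular, eqns.~(\ref{stat}) and (\ref{rev}) show that its mean is $\simeq-\beta c_F'(u)$.

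Hence eqn.~(\ref{resp}) equals, up to $o(1)$,
\begin{equation}
-\beta\,\E\int_0^L\left[(c_Fc_G)'(u)-c_F'(u)c_G(2L-u)-c_G'(u)c_F(2L-u)\right]du=\beta\,\E\, c_F(0)c_G(0)+O(\E\delta_L)+o(1).
\end{equation}
In the last two terms an integration by parts lets us replace the differentiated factor by its approximation (b), after which (a) applies. This proves eqn.~(\ref{fdt}).

\subsection{The TAP equations}

Let $m=\mu\sigma$, $w_i=1-m_i^2$, $v=\langle w\rangle$ and $\chi=\beta v$, with $\langle\cdot\rangle$ now the average over sites. Take $f(\sigma,h)$ bounded, with three bounded derivatives in $h$. Write $f_i=f(\sigma_i,h_i)$, $f'=\partial f/\partial h$ and
\begin{equation}
X_i={\rm Cov}_\mu(f_i,\,h_i-\chi\sigma_i)-v\,\mu f_i' .
\end{equation}
Use eqn.~(\ref{fdt}) with $F_i=f_i\tanh X_i$ and $G=\sigma$. Each $X_i^{ij}$ is bounded independently of $N$, since $Z_{ij}$ and $h_i$ have bounded variance. These derivatives are therefore negligible, as in (i). The remaining part of $F_i^{ij}$ is $\sigma_jf_i'\tanh X_i$. On summing over $j$ it produces a self-averaging overlap with mean $\simeq v-\delta_L^2$. Letting $L\to\infty$ we obtain $\E\langle X\tanh X\rangle\to0$. Since $\langle X^2\rangle\le C$, it follows that $\E\langle|X|\rangle\to0$.

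Consider the distribution of $(\sigma_i,h_i)$ under $\mu$ at a randomly chosen site. These random distributions are tight, because $\langle\mu h^2\rangle\le9$. In any limit of them $X_i=0$ for a countable dense set of $f$. By Stein's characterization, $h_i$ given $\sigma_i$ is then Gaussian, with mean $(Jm)_i+\chi(\sigma_i-m_i)$ and variance $v$. By eqn.~(\ref{ls}), $\sigma_i$ given $h_i$ has mean $\tanh\beta h_i$. Bayes' rule makes these compatible only if $m_i=\tanh y_i$, where $y=\beta(Jm-\chi m)$; for $v=0$ this is immediate. Thus, in probability,
\begin{equation}
\langle(m-\tanh y)^2\rangle\to0,\qquad (\sigma,J\sigma)-\chi v\to0,
\label{tap}
\end{equation}
the second statement being the case $f=\sigma$.

\subsection{Stability}

Let $W={\rm diag}(w_i)$ and let $\mathcal H=W^{-1}+\beta^2v-\beta J$ be the bulk part of the TAP Hessian. For fixed $z=i\eta$, $\eta>0$, put $\cG=(\mathcal H-z)^{-1}$. Pastur's theorem \cite{Pastur} states that $N^{-1}{\rm Tr}\,\cG-g\to0$, where $g$ is the unique solution with ${\rm Im}\,g>0$ of
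\begin{equation}
g=\langle\psi\rangle;\qquad \psi_i=\frac{w_i}{1+\omega w_i},\qquad\omega=\beta^2(v-g)-z.
\label{pastur}
\end{equation}
It applies although $W$ depends on $J$. For each fixed $W$, Gaussian concentration bounds the probability of a given deviation by $2e^{-cN^2}$, and a net of $C^N$ choices of $W$ suffices. The imaginary part of eqn.~(\ref{pastur}) gives $1-\beta^2\langle|\psi|^2\rangle=\eta/(\eta+\beta^2{\rm Im}\,g)>0$. Hence $|g|\le T$, and $g$ and $\psi$ are Lipschitz in $w$ at fixed $z$.

We use eqn.~(\ref{fdt}) with $F_i=\Psi\psi_i\sigma_i$, $\Psi=\omega\,\overline{(v-g)}$, and $G=\cG\sigma$. Let $\mathsf K$ be the matrix $K(\sigma_k,\sigma_l)$. Derivatives of $\Psi\psi_i$ are bounded and negligible as before. For the dependence of $\cG$ on $w$, note that $m^{ij}={\rm Cov}(\sigma,Z_{ij})$ has bounded length, by eqn.~(\ref{grad}), and that $W^{-1}\cG$ has bounded norm. These terms are therefore at most a constant times
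\[
N^{-2}\sum_{ij}\Big(\sum_k|B_{jk}B'_{ki}|^2\Big)^{1/2}=O(N^{-1/2}),
\]
with $B,B'$ of bounded norm. The explicit dependence on $J$ gives $\beta(\cG_{ji}\cG_{jk}+\cG_{jj}\cG_{ik})$, of which only the second term survives. It contributes
\[
\beta g\Psi N^{-1}\mu{\rm Tr}(\psi\cG\mathsf K)\simeq\beta g\Psi(\psi\sigma,\cG\sigma)+O(\delta_L).
\]
Multiply eqn.~(\ref{fdt}) by $\beta$, insert $\beta J\cG=(\psi^{-1}+\beta^2g)\cG-1$, and let $L\to\infty$. The result is
\begin{equation}
\E\,\Psi\left[(\sigma,\cG\sigma)(1-\beta^2\langle w\psi\rangle)-\langle w\psi\rangle\right]\to0.
\end{equation}
By eqn.~(\ref{pastur}), $\omega\langle w\psi\rangle=v-g$ and $\omega(1-\beta^2\langle w\psi\rangle)=-z$. Hence $\E|v-g|^2\le C\eta\,\E|(\sigma,\cG\sigma)|+o(1)$, with $C$ independent of $\eta$. Splitting the covariance as in eqn.~(\ref{split}), and using $N^{-1}{\rm Tr}\,\cG\cG^\dagger\simeq{\rm Im}\,g/\eta$,
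\begin{equation}
\eta|(\sigma,\cG\sigma)|\le C_L\sqrt\eta+\delta_L^2+o(1).
\end{equation}
By eqn.~(\ref{plateau}), $v-g$ and $\omega$ therefore vanish in probability when we take the limit along the sequence and then $\eta\to0$.

Two conclusions follow. First, $\psi_i-w_i\to0$ uniformly, so $\beta^2\langle w^2\rangle\le1+o(1)$. Second, integrating Pastur's theorem in $z$ from $i\infty$,
\begin{equation}
N^{-1}\ln|\det[(\mathcal H-i\eta)W]|\simeq\langle\ln|1+\omega w|\rangle+\tfrac12\beta^2{\rm Re}\,g^2=\tfrac12\chi^2+o_\eta(1).
\label{det}
\end{equation}
By eqn.~(\ref{tap}) and the continuity of $g$ in $w$, both remain true when $m$ is redefined as $\tanh y$, as it is from now on.

\subsection{Counting}

For any $y\in\mathbb R^N$ define the TAP residual $\mathcal T(y)=y+\beta^2vm-\beta Jm$. Let $\sigma$ be drawn from $\mu$. By eqn.~(\ref{grad}) and the last two subsections, with high probability $\sigma$ is accompanied by a vector $y$ for which eqn.~(\ref{det}) holds and
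\newline (i) $|y|^2\le CN$ and $|\mathcal T(y)|^2=o(N)$;
\newline (ii) $(\sigma-m)\cdot m$ and $(\sigma-m)\cdot y$ are $o(N)$, and $(\sigma-m)\cdot J(\sigma-m)=N\chi v+o(N)$;
\newline (iii) the empirical distribution $\pi_y$ obeys Plefka's condition up to $o(1)$, and $e(\pi_y)=e+o(1)$.
\newline
The last equality follows on expanding $H(\sigma)$ about $m$ and using (i), (ii) and the self-averaging of $H$. Call such a $\sigma$ `good'.

If $e<e_0-\epsilon$, then $\pi_y$ approaches the compact set of distributions with $\langle y^2\rangle\le C$, $\beta^2\langle w^2\rangle\le1$ and $e(\pi)\le e_0-\epsilon$. On this set $q\ge2\epsilon T$, since $e(\pi)\ge\chi/2$ and $e_0\le\beta/2$. We count the good $\sigma$ with $\pi_y$ near a given member $\pi$ of the set. Here $\approx$ and $\lesssim$ ignore factors $e^{cN}$ in which $c$ can be made arbitrarily small.

The solutions $y$ are only approximate and may be marginal, so we count by volume. Let $M=\mathcal HW$, the Jacobian of $\mathcal T$ at fixed $v$, and let $\alpha$ be small. Since $W^{-2}\le2\mathcal H^2+C$,
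\[
M^{\rm T}M+\alpha^2\le(1+2\alpha^2)\,W(\mathcal H^2+C\alpha^2)W .
\]
Eqn.~(\ref{det}) then gives $\det(M^{\rm T}M+\alpha^2)^{1/2}\lesssim e^{N\chi^2/2}$.

Add to $y$ a centred Gaussian vector $\xi$ of covariance $\lambda^2(M^{\rm T}M+\alpha^2)^{-1}$, with $\lambda\ll\alpha^3$. With probability at least $1/2$ we have $|\xi|\le2\lambda\sqrt N/\alpha$ and $|M\xi|\le(\lambda+o(1))\sqrt N$, while the other terms in $\mathcal T(y+\xi)$ have length $O(\lambda^2\sqrt N/\alpha^2)$. A set of Gaussian measure at least $1/2$ has volume at least the exponential of the Gaussian entropy, less $o(N)$. Each good $\sigma$ therefore has a volume of vectors $y'$ of at least
\begin{equation}
\Omega\approx(2\pi{\rm e}\lambda^2)^{N/2}e^{-N\chi^2/2}
\end{equation}
for which $|\mathcal T(y')|\le(1+\alpha)\lambda\sqrt N$, $|y'|^2\le CN$, $\pi_{y'}$ is near $\pi$, and (ii) holds to arbitrary accuracy.

We compare this with the mean total volume. Give $J$ independent diagonal entries of variance $2/N$, which changes it by $o(1)$ in norm. For fixed $y$, the vector $\beta Jm$ is then Gaussian with covariance $\beta^2(q+mm^{\rm T}/N)$. Its density at $y+\beta^2vm$ is
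\[
\approx(2\pi\beta^2q)^{-N/2}\exp N\left[-\frac{\langle(y+\beta^2vm)^2\rangle}{2\beta^2q}+\frac{(\langle my\rangle+\beta^2qv)^2}{4\beta^2q^2}\right]
=e^{N(d^2-\chi^2/2)}\prod_i\frac{e^{-y_i^2/2\beta^2q}}{\sqrt{2\pi\beta^2q}}.
\]
Multiply by the volume of the ball allowed to $\mathcal T$ and integrate over $y$, using Sanov's upper bound. The mean volume of approximate solutions near $\pi$ is $\lesssim\Omega e^{N\Sigma(\pi)}$. If $\Sigma(\pi)<0$, Markov's inequality shows that with high probability there is no good $\sigma$ near $\pi$.

Otherwise $\pi$ is admissible, and we sum over $\sigma$ as well. Each $\sigma$ satisfying (ii) has probability $\approx e^{-N\langle s\rangle}$ under the product distribution with mean $m$, so their number is $\lesssim e^{N\langle s\rangle}$. For each of them $\sigma-m$ is close to its projection $x$ orthogonal to $m$. The variable $x\cdot Jx$ is independent of $Jm$ and has variance close to $2Nv^2$, so the last condition in (ii) has probability $\lesssim e^{-N\chi^2/4}$. Dividing by $\Omega$, the number of good $\sigma$ near $\pi$ is $\lesssim e^{NS(\pi)}$ with high probability.

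Finitely many neighbourhoods cover the compact set, and only those with $e(\pi)$ close to $e$ contribute. The good configurations carry all but an arbitrarily small part of the weight of $\nu P_r$. Eqn.~(\ref{later}) and Proposition A now give $S\le S_0+\kappa(e_0-e)+\epsilon$, with probability tending to one, whenever $e<e_0-\epsilon$. This contradicts the choice of the sequence and proves Proposition B.

\section{Entropy of the metastable states}

It remains to prove Proposition A. In this section $e=e(\pi)$, $S=S(\pi)$ and $\Delta=\beta d$.

For $\theta<1$, take the trial density under which $y-\theta\tanh y$ is a centred Gaussian of variance $\beta^2q$. The relative entropy of $\pi$ with respect to it is non-negative, which is the inequality
\begin{equation}
\Sigma\le T^2\left[(\Delta-\theta)^2-\theta^2/2\right]+\langle\ell(\theta w)\rangle;\qquad \ell(x)=-\ln(1-x)-x.
\label{transport}
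\end{equation}
If $\Delta<0$, the choice $\theta=\Delta$ and Plefka's condition would give $\Sigma<0$. So $d\ge0$. Plefka's condition also gives $\chi\le1$, and $e\le\beta/2$ gives $d\le\beta q/2$.

With $\zeta=2d+\chi$ we have $2e=q\zeta+\chi$. Hence $q(2e-\zeta)=\chi(1-2Te)\ge0$ and $d=e-\chi+v\zeta/2$, which together imply
\begin{equation}
d+(1-Te)\chi\le e.
\label{triangle}
\end{equation}
This inequality remains true if $e$ or $T$ is increased.

\subsection{Above the transition}

For $T\ge1$ use $s\le\ln2-m^2/2$ and $\Sigma\le d^2\le\beta qd/2=\beta^2q^2/4-\beta(e_0-e)/2$. Then, as required,
\[
S\le\ln2-\beta^2/4-(1-\beta^2)q/2-\beta(e_0-e)/2\le S_0+\kappa(e_0-e).
\]

\subsection{Intermediate temperatures}

Let $1/2\le T\le1$, so that $e\le\bar e=(3-T^2)/4$. Eqn.~(\ref{triangle}) implies
\begin{equation}
\chi\le1.05-0.76\Delta\qquad\text{for }\Delta\ge1/3.
\label{line}
\end{equation}
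Indeed $T/(1-T\bar e)\ge0.76$, and the concave function $\bar e(1+0.796T)-T/3-0.796$ is negative and decreasing at $T=1/2$.

As a function of $w$, $s=\ln2-\sum_{n\ge1}(1-w)^n/(2n(2n-1))$. Term by term,
\begin{equation}
s(w)\le s(w_0)+s'(w_0)(w-w_0)-c(w_0)(w-w_0)^2,
\label{parab}
\end{equation}
where $c(w_0)\ge1/12$ is fixed by equality at $w=1$. Also $\ell(\theta w)\le\ell(\theta)w^2$ for $\theta\ge0$.

{\it The case $\Delta\le1/2$.} For $0\le\theta\le0.35$ we have $\ell(\theta)<1/12$. Eqns.~(\ref{transport}) and (\ref{parab}) with $w_0=v$ then give
\begin{equation}
S\le S^*(T)+T^2\Gamma;\qquad S^*(T)=\max_v\left[s(v)-\frac{v^2}{4T^2}\right],\qquad \Gamma=(\Delta-\theta)^2-\frac{\theta^2}2+\ell(\theta)\chi^2.
\end{equation}
We can always arrange $\Gamma<0.00037$:
\newline (i) If $1/3\le\Delta\le1/2$, take $\theta=0.35$. After inserting eqn.~(\ref{line}), $\Gamma$ is convex in $\Delta$ and negative at both ends.
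\newline (ii) If $\Delta\le1/3$ and $\chi\le7/8$, take $\theta=\Delta$. Since $\ell(\Delta)\le0.65\Delta^2$, we have $\Gamma\le0$.
\newline (iii) If $\chi>7/8$, then $\Delta\le0.1$, and $\theta=\Delta$ gives $\Gamma\le\ell(0.1)-0.005$. For otherwise $T^2/5\le q\le1-7T/8$, and eqn.~(\ref{func}) would give $e-\bar e\ge0.125-0.283T+0.1625T^2>0$.

The maximum defining $S^*$ is at $v={\rm sech}^2y$, where $T^2=\sinh y/(y\cosh^3y)$. There $(dS^*/dT)^2=y^3\cosh y/(4\sinh^3y)$. This decreases with $y$, because $2y(2+\cosh2y)\ge3\sinh2y$, and so $S^*$ is convex in $T$. Its end values are $S^*(1)=\ln2-1/4<0.44315$ and $S^*(1/2)<0.19571$, the latter at $y\approx1.1215$. Hence $S\le0.495T-0.0514=S_0$.

{\it The case $\Delta\ge1/2$.} Take $\theta=0.545$ and $w_0=0.2$. To four places $s(w_0)=0.2066$, $s'(w_0)=0.8070$ and $c(w_0)=0.2486$, while $\ell(\theta)=0.2425$. Thus $s(w)+\ell(\theta w)\le0.036+0.905w$. Moreover
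\[
-0.045T\le d-\theta T\le\bar e-\theta T-(1-T\bar e)\chi\le0.415-0.656\chi,
\]
since the third expression decreases with $T$. Therefore
\[
S\le0.036+0.905T\chi-\chi^2/4+(0.415-0.656\chi)^2-0.146T^2 .
\]
This is convex in $\chi$, and $0\le\chi\le0.67$ by eqn.~(\ref{line}). At either end it is below $0.192$ for $T=1/2$, and its slope in $T$ is below $0.47$. Again $S\le S_0$.

\subsection{Low temperatures}

Here a different trial density is needed. For $0\le x\le0.58$ let
\[
k(y)=s-x|y|(1-|m|)-(5/6-0.24x)\,w .
\]
We first show that, for any centred Gaussian average $\langle\cdot\rangle_0$,
\begin{equation}
\langle e^{x|y|+k}\rangle_0\le\langle e^{x|y|}\rangle_0 .
\label{dv}
\end{equation}
For $y\ge0$ and $z=e^{-2y}$,
\[
\rho(y)\equiv\frac kw=\frac{(1+z)^2\ln(1+z)}{4z}+\frac{(1-x)y(1+z)}2-\frac56+0.24x .
\]
Expanding the first term in $z$ gives an alternating series, whence
\[
\rho''\ge z\left[\tfrac32+\tfrac43z-\tfrac34z^2+2(1-x)(y-1)\right]\ge0,
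\]
the last step using $2y\ge1-z$. As $\rho(0)<0$, the function $k$ changes sign once, from negative to positive. The Gaussian weight is decreasing, so it suffices to show that $\int_0^\infty(e^k-1)e^{xy}dy\le0$.

Convexity, together with $\rho(0)<0$, $\rho(3/2)\le0.223$ and $\rho'\le1/2$, gives $\rho\le0.141\cosh y$. From below, $\rho\ge\rho(0)>-0.141$ when $x=0$, and $\rho\ge3z/8+0.21y-0.445>-0.21$ when $x=0.58$. Since $e^k-1-k$ is convex in $x$, these end-point bounds imply $e^k-1\le k+(0.0105+0.05x)w$.

Now put
\[
p(x)=\int_0^\infty(1-m)e^{xy}dy=\sum_{n\ge0}p_nx^n;\qquad p_n=2^{-n}\sum_{l\ge1}(-1)^{l-1}l^{-n-1}.
\]
Integrating by parts,
\[
\int_0^\infty(e^k-1)e^{xy}dy\le\sum_{n\ge0}[(n+2)p_{n+1}-np_n]x^n-(0.8228-0.29x)(1+xp(x)).
\]
The first series begins $0.8225+0.265x+0.023x^2$ and its later coefficients are negative. The second begins $0.8228+0.280x+0.137x^2$ and its later coefficients are positive, as $p_{n+1}\ge p_n/2$. This proves eqn.~(\ref{dv}).

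Let $T\le T_j$ and $e\le e_j$. Put $a=x\beta\sqrt q$ and let $\Phi$ be the standard normal distribution function. The Gibbs variational inequality, eqn.~(\ref{dv}) and $\langle my\rangle=\beta q\zeta$ give
\begin{equation}
S\le d^2-\frac{\chi^2}4+\frac56T\chi-a\left[\sqrt q\,\zeta+\frac{0.24T^2\chi}{\sqrt q}\right]+\frac{a^2}2+\ln2\Phi(a).
\label{low}
\end{equation}
We simplify this in two steps.

First, $\sqrt q\,\zeta=d+e-\zeta(1-\sqrt q)^2/2$, with $(1-\sqrt q)^2\le v^2/(4\sqrt q)$ and $q\zeta\chi\le e^2$. The square bracket is therefore at least
\[
d+e+T^2\chi\left(0.24q^{-1/2}-e_j^2q^{-3/2}/8\right)\ge d+e+0.17T^2\chi .
\]
The last inequality holds because the expression in parentheses is concave in $q^{-1/2}$ and exceeds $0.17$ at both $q=1$ and $q=1-T_j$, for each column of Table I.

Second, $\ln2\Phi(a)+0.22a^2-0.73a\le0.015$ for $0\le a\le1.31$. The derivative of the left side is convex, since $\Phi'/\Phi$ is \cite{Sampford}. It thus suffices to check the single interior maximum, $0.0142$ at $a\approx0.49$, and the end value $0.0145$.

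Choose $a=(d+e+0.17T^2\chi-0.73)_+/0.56$. By eqn.~(\ref{triangle}), $0.56a\le(2e_j-0.73-\chi/2)_+\le q(2e_j-0.73)$. Hence $a\le1.31$ and $x\le T_j(2e_j-0.73)/0.56\le0.58$, so the choice is allowed. Eqn.~(\ref{low}) becomes
\begin{equation}
S\le Q\equiv0.015+d^2-\frac{(d+e+0.17T^2\chi-0.73)_+^2}{1.12}-\frac{\chi^2}4+\frac56T\chi .
\end{equation}
At fixed $d$ and $\chi$, $Q$ increases with $T$ and $\partial Q/\partial e\ge-1.31$. It is therefore enough to show that $Q\le S_j$ for $(T,e)=(T_j,e_j)$, over the triangle defined by $d,\chi\ge0$ and eqn.~(\ref{triangle}).

Since $Q$ is convex in $d$, its maximum has either $d=0$ or equality in eqn.~(\ref{triangle}). If $d=0$, or if the positive part vanishes, then
\[
Q\le0.015+(0.73-e_j)^2+25T_j^2/36<S_j.
\]
Otherwise $Q$ is a concave quadratic in $\chi$. With $A=2e_j-0.73$, $U=1-T_je_j$ and $V=U-0.17T_j^2$, its maximum is
\begin{equation}
0.015+e_j^2-\frac{A^2}{1.12}+\frac{(5T_j/6-2e_jU+AV/0.56)^2}{1-4U^2+V^2/0.28}.
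\end{equation}
For $j=0,\dots,9$ this equals, to five places,
\[
0.19539,\ 0.17599,\ 0.15787,\ 0.14111,\ 0.12580,\ 0.11214,\ 0.10018,\ 0.09009,\ 0.07988,\ 0.07269 .
\]
Each is below the corresponding $S_j$. This proves Proposition A and completes the proof of the theorem.

\section*{Conclusions}

Although it cannot be relied upon to equilibrate, plain simulated annealing of the SK model reaches an energy per spin below $-0.73$ in a number of updates linear in $N$. This is well beyond the $-1/2$ supplied by the known sampling theorems and the $-2/\pi$ of spectral rounding, and it is lower than the energies measured after a sudden quench. No knowledge of replica symmetry breaking enters the proof.

We have not shown that annealing reaches Parisi's value $-0.763$, nor estimated how large $\Theta$ must be. A more accurate treatment of the variational problem of eqn.~(\ref{func}) would improve the constant. Closing the gap entirely seems to need more, since our count includes all stable TAP states and not only those that the dynamics can find.

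\end{document}
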